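\documentclass[reqno]{amsart}
\usepackage[scale=0.75, centering, headheight=14pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[citecolor=blue,colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{Teo}{Theorem}[section]
\newtheorem{lemma}[Teo]{Lemma}
\newtheorem{prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[Teo]{Remark}

\begin{document}

\title[Regularity of extremal mappings]{A sharp criterion for the regularity of extremal mappings of finite distortion}
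\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Psi$ be smooth and convex, with $\Psi'>0$. We prove that the planar homeomorphisms minimizing $\int\Psi(K_f)$ are all diffeomorphisms if and only if $\int^\infty\Psi^{-2}\Psi'\log^+\log^+\Psi'\,dt<\infty$. Otherwise some minimizer is nowhere $C^1$. This disproves a conjecture of Astala, Iwaniec, Martin and Onninen.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns orientation-preserving homeomorphisms $f$ of finite distortion between planar domains which minimize the \emph{mean distortion}
\begin{equation}\label{energy}
\E(f)\doteq\int_\Omega\Psi(K_f)\,dz,\qquad K_f\doteq\frac{|Df|^2}{2\det Df}.
\end{equation}
Throughout, $\Psi:[1,\infty)\to(0,\infty)$ is smooth and convex, and $\Psi'>0$. No growth condition is imposed.

\medskip

Let $\D$ be the unit disc. We write $\F$ for the class of orientation-preserving homeomorphisms of $\overline\D$ onto itself which have finite distortion in $\D$ and satisfy $K_f\in L^1(\D)$. Those which agree with a given $f_0\in\F$ on $\partial\D$ form the class $\F(f_0)$. A homeomorphism $f$ of finite distortion on a domain $\Omega$ is a \emph{local minimizer} if $\Psi(K_f)\in L^1_{\loc}(\Omega)$ and $\int_U\Psi(K_f)\le\int_U\Psi(K_g)$ whenever $U\Subset\Omega$ is open and $g$ is a homeomorphism of finite distortion equal to $f$ outside a compact subset of $U$.

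\medskip

Problems of this kind go back to L. Ahlfors' proof of Teichm\"uller's theorem \cite{Ah}. In the work that began their systematic study, K. Astala, T. Iwaniec, G. Martin and J. Onninen conjectured that for smooth, increasing and convex $\Psi$ every homeomorphic minimizer is a $C^{1,\alpha}$ diffeomorphism, see \cite[Conjecture 13.1]{AIMO} and \cite[Conjecture 21.2.1]{AIM}. A companion form of the conjecture asks for a unique, diffeomorphic minimizer in $\F(f_0)$ whenever $\E(f_0)<\infty$, see \cite[Conjecture 1.1]{MY3} and, for $\Psi(t)=t^p$, \cite{IMO}.

\begin{rem}\label{rem:var}
The inverse $h=f^{-1}$ minimizes the polyconvex energy $\int\Psi(K_h)\det Dh\,dw$. Formally, domain variations of $h$ show that the \emph{Ahlfors--Hopf differential}
\begin{equation}\label{AH}
\Phi\doteq\Psi'(K_h)\,h_w\overline{h_{\bar w}}
\end{equation}
is holomorphic. If $\Psi$ grows faster than every power, these variations may have infinite energy, so a minimizer need not solve any equation a priori. If $\Psi$ grows slowly, minimizing sequences need not be equicontinuous, so existence is in doubt.
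\end{rem}

For $\Psi(t)=t$ the minimizer is the inverse of a harmonic extension \cite{AIMO,HKO}. For $\Psi$ of linear growth, A. Guerra and R. Tione \cite{GT} recently proved that $h$ is $C^1$, and a smooth diffeomorphism off a discrete set. For power-like $\Psi$, G. Martin and C. Yao \cite{MY3} obtain a relaxed minimizer which is a diffeomorphism onto its image. Their result leaves open whether its inverse collapses continua, which they call hairs, to boundary points. They also treat exponential and $L^p$ distortion between Riemann surfaces \cite{MY2,MY4}. For exponential distortion in a planar domain, they prove regularity under the assumption that \eqref{AH} is holomorphic \cite{MY2}. Uniqueness has been studied in \cite{MY1,Zhu}.

\medskip

We determine the integrands for which the conjecture is true.

\begin{Teo}\label{thm:main}
The following are equivalent:
\begin{enumerate}
\item\label{it1} the integrand satisfies
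\begin{equation}\label{L}
\int_1^\infty\frac{\Psi'(t)}{\Psi(t)^2}\,\log^+\log^+\Psi'(t)\,dt<\infty;
\end{equation}
\item\label{it2} for every $f_0\in\F$ with $\E(f_0)<\infty$ there is exactly one minimizer of $\E$ in $\F(f_0)$, and it is a $C^\infty$ diffeomorphism of $\D$;
\item\label{it3} every local minimizer, on every domain, is a $C^\infty$ diffeomorphism.
\end{enumerate}
\end{Teo}

Condition \eqref{L} holds if $\Psi'\le\exp\exp(\Psi^\alpha)$ for large $t$ and some $\alpha<1$. This covers $t^p$, $\exp(t^\gamma)$, $e^{pt}$ and all iterated exponentials. It can fail for $\alpha=1$. Indeed, let $P$ be smooth and nondecreasing with $y\le P(y)\le\exp\exp y$, and let $P$ equal each of these two bounds on infinitely many disjoint intervals of the form $[y,2y]$. The solution of $\Psi'=P(\Psi)$, $\Psi(1)=1$, exists for all $t\ge1$, since $\int^\infty dy/P=\infty$. It is convex, and the integral in \eqref{L} equals $\int_1^\infty y^{-2}\log^+\log^+P(y)\,dy=\infty$. Hence \emph{both forms of the conjecture are false}. Our second theorem shows that even partial regularity fails.

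\begin{Teo}\label{thm:rigid}
Assume that \eqref{L} fails. Then there is $f\in\F$ with $\E(f)<\infty$ such that every $g\in\F(f)$ with $\E(g)<\infty$ has the same Beltrami coefficient as $f$ almost everywhere. In particular $f$ minimizes $\E$ in $\F(f)$. Moreover, $f$ is neither quasiconformal nor $C^1$ on any nonempty open subset of $\D$.
\end{Teo}

This should be compared with L. C. Evans' theorem \cite{Ev}, by which minimizers of smooth, strongly quasiconvex energies of controlled growth are smooth on an open set of full measure. We do not address weighted energies, nor the degenerate case $\Psi'(1)=0$.

\medskip

Our starting point is an idea of J. Hirsch, C. Mooney and R. Tione \cite{HMT}, who used it for the prescribed vertical mean curvature system. The Hopf differential is elliptic on quasiconformal matrices, so its regularity passes to the map through difference quotients and the fact that the determinant is a null Lagrangian. The points where the gradient might vanish are then excluded by a degree argument. We carry out both steps for the nonlinear differential \eqref{AH}. They give diffeomorphic solutions $f_N$ for truncations of $\Psi$, and they reduce the $C^1$ convergence of the $f_N$, off a discrete set, to a local bound for their distortion.

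That bound is the only place where \eqref{L} is used. We prove it by adapting Y. Domar's iteration for subharmonic functions \cite{Do} to a degenerate equation solved by $K_{f_N}$. Hairs are ruled out by propagating them along the trajectories of $\Phi$, in the manner of J.-M. Bony \cite{Bo}, and by a Reich--Strebel inequality with a remainder term. For Theorem \ref{thm:rigid} we reverse Domar's iteration, using a quantitative version of Runge's pole pushing. It produces long chains of discs that carry very little energy, but that no map of finite energy can stretch. Runge's theorem was used in a similar spirit, for the maximal distortion, by V. Bo\v zin, N. Lakic, V. Markovi\'c and M. Mateljevi\'c \cite{BLMM}.

\medskip

Section \ref{sec:prel} collects notation and known results. Section \ref{sec:proof} deduces Theorem \ref{thm:main} from statements established afterwards: the ellipticity of \eqref{AH} (Section \ref{sec:alg}), and the regularity theorem, the distortion bound and the absence of hairs (Section \ref{sec:aux}). Section \ref{sec:rigid}, which relies only on Section \ref{sec:prel}, proves Theorem \ref{thm:rigid}. The Reich--Strebel inequality is treated in Appendix \ref{app}.

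\section*{AI statement}
The arguments and the text of this manuscript were produced by an AI system.

\section{Preliminaries and notation}\label{sec:prel}

\subsection{Notation}
We identify $\R^2$ with $\C$, and set $a^\perp\doteq ia$ and $\nabla^\perp u\doteq(\nabla u)^\perp$. Matrices carry the Euclidean product $\langle\cdot,\cdot\rangle$ and its norm. Writing $Xz=X_+z+X_-\bar z$ for $X\in\R^{2\times2}$, we have
\begin{equation}\label{alg}
\det X=|X_+|^2-|X_-|^2,\qquad|X|^2=2|X_+|^2+2|X_-|^2.
\end{equation}
For $\det X>0$ we let
\[
k\doteq\frac{|X_-|}{|X_+|},\qquad\sigma\doteq\frac{1+k}{1-k},\qquad K\doteq\frac{|X|^2}{2\det X}=\frac{\sigma+\sigma^{-1}}2,\qquad A\doteq\det X\,(X^TX)^{-1}.
\]
The matrix $A$ has eigenvalues $\sigma^{\pm1}$, with $\sigma\le2K$. It contains the same information as the Beltrami coefficient $X_-/X_+$. For $X=Df$ we write $\sigma_f,K_f,A_f$. The letter $C$ denotes constants that may change from line to line.

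\subsection{Mappings of finite distortion}
All our homeomorphisms preserve orientation. A homeomorphism $f\in W^{1,1}_{\loc}$ has \emph{finite distortion} if $Df=0$ a.e.\ on $\{\det Df=0\}$. On that set we put $K_f=1$ and $A_f=\Id$.

\begin{Teo}\label{thm:known}
The following hold.
\begin{enumerate}
\item\label{k1} Let $f$ be a homeomorphism of finite distortion between bounded domains, with $K_f\in L^1$. Then $h=f^{-1}$ lies in $W^{1,2}$, has finite distortion and maps null sets to null sets. Moreover, $\det Df>0$ and $Dh(f)=(Df)^{-1}$ a.e.
\item\label{k2} Let $A$ be a measurable field of positive symmetric matrices of determinant one on $\C$, equal to $\Id$ outside a compact set, whose largest eigenvalue $\sigma$ is locally integrable. If $\int_0^1\big(\int_{\partial B_r(z)}\sigma\big)^{-1}dr=\infty$ for all $z\in\C$, then $A=A_f$ a.e.\ for some homeomorphism $f:\C\to\C$ of finite distortion.
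\item\label{k3} Let both components of $h\in W^{1,2}(\D,\R^2)\cap C(\overline\D,\R^2)$ solve $\dv(a\nabla u)=0$, where $a$ is measurable, symmetric, bounded and uniformly positive. If $h$ maps $\partial\D$ homeomorphically onto itself, then $h$ is a homeomorphism of $\overline\D$.
\item\label{k4} Bounded quasiregular maps are locally H\"older continuous, with estimates depending only on their bound and their distortion, and isolated points are removable for them. A quasiconformal map with H\"older continuous Beltrami coefficient is locally $C^{1,\alpha}$, and its Jacobian does not vanish.
\end{enumerate}
\end{Teo}

For \eqref{k1} see \cite{HK} and \cite[Section 3.3]{AIM}. Item \eqref{k2} is Lehto's theorem \cite[Theorem 20.9.4]{AIM}, and \eqref{k3} is due to G. Alessandrini and V. Nesi \cite{AN}. For \eqref{k4} see \cite[Chapters 3, 5 and 15]{AIM}. By \eqref{k1} and the area formula, every $g\in\F$ and every Borel vector field $\xi$ satisfy
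\begin{equation}\label{cov}
\int_\D\big|(Dg^{-1})^T\xi(g^{-1})\big|^2dw=\int_\D A_g\xi\cdot\xi\,dz.
\end{equation}
In particular $\int|Dg^{-1}|^2=2\int K_g$.

\subsection{The mean distortion functional}\label{s:fun}
Passing to $a\Psi+b$ with $a>0$ changes neither the minimizers nor the validity of \eqref{L}. We therefore assume $\Psi(1)=\Psi'(1)=1$. Then $\Psi(t)/t$ is nondecreasing and $\Psi(t)\ge t$. The function
\[
\Lambda(\sigma)\doteq\Psi\Big(\frac{\sigma+\sigma^{-1}}2\Big),\qquad\text{with }\ \Lambda'(\sigma)=\tfrac12(1-\sigma^{-2})\Psi'(K),
\]
is increasing and strictly convex on $[1,\infty)$, and $\Lambda(\sigma)\ge\max\{1,\sigma/2\}$.

If $\Psi'$ is bounded, \eqref{L} holds. Otherwise let $t_i$, $i\ge1$, be the least $t$ with $\log\Psi'(t)=2^i$. Summing the identities $1/\Psi(t_i)=\int_{t_i}^\infty\Psi'\Psi^{-2}dt$, we find
\begin{equation}\label{Lsum}
\eqref{L}\quad\Longleftrightarrow\quad\sum_i\frac1{\Psi(t_i)}<\infty.
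\end{equation}

For $\det X>0$ we define $H(X)\doteq\Psi'(K(X))X_+\overline{X_-}$, so that \eqref{AH} reads $\Phi=H(Dh)$.

We call $\Psi$ \emph{eventually affine} if it is affine on some $[T,\infty)$. In this case we put $c(t)\doteq\int_t^Ts\Psi''(s)\,ds\ge0$ and, for all $X\in\R^{2\times2}$,
\begin{equation}\label{W}
W(X)\doteq\max_{1\le t\le T}\Big[\tfrac12\Psi'(t)|X|^2+c(t)\det X\Big].
\end{equation}
The $t$-derivative of the bracket is $\Psi''(t)(\frac12|X|^2-t\det X)$. So the maximum is attained at $t(X)\doteq\min\{K(X),T\}$, where $K(X)\doteq\infty$ if $\det X\le0$. It follows that
\begin{equation}\label{W2}
W(X)=\big[\Psi(K(X))+T\Psi'(T)-\Psi(T)\big]\det X\quad\text{if }\det X>0,
\end{equation}
and $W(X)=\frac12\Psi'(T)|X|^2$ if $K(X)\ge T$. Thus $W$ is $2$-homogeneous and smooth away from $0$, and $DW$ is Lipschitz. By \eqref{W}, $W-\frac12|X|^2$ is nonnegative and polyconvex. Finally, with $t=t(X)$,
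\begin{equation}\label{DW}
DW(X)=X\big[\Psi'(t)\Id+c(t)A(X)\big],\qquad X^TDW(X)-W(X)\Id=\Psi'(t)\big[X^TX-\tfrac12|X|^2\Id\big].
\end{equation}
Here $c(t)A(X)$ is read as $0$ when $t=T$, so the first bracket is bounded and uniformly positive. For such $\Psi$ we extend $H$ to all matrices by $H(X)\doteq\Psi'(t(X))X_+\overline{X_-}$.

\subsection{Quadratic differentials}\label{s:qd}
Let $\Phi\not\equiv0$ be holomorphic in $\D$. Off its zeros there are \emph{natural coordinates} $x+iy=\int\sqrt\Phi\,dw$, unique up to sign and translation. Rectangles, horizontal arcs and vertical trajectories always refer to these coordinates. The $\Phi$-length is $\int|\Phi|^{1/2}|dw|$, and the $\Phi$-area is $\int|\Phi|$. Near a zero of order $n$ the differential equals $w^ndw^2$ in a suitable chart, in which $n+2$ radial vertical \emph{prongs} leave the origin. Only countably many vertical trajectories end at a zero. We call the others \emph{leaves}.

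We need the following facts from \cite[\S\S14--16]{St}. Horizontal arcs are geodesics, and so are vertical curves which enter and leave each zero they meet along different prongs. Every geodesic arc is the unique shortest path between its endpoints. Every maximal geodesic is a simple curve which tends to $\partial\D$ in both directions.

In particular, each leaf divides $\D$ into two components and meets a horizontal arc at most once. Sliding along leaves preserves $|dx|$. Hence the Lebesgue measures on horizontal arcs patch together to a measure $\nu$ on the set of leaves. For $w\in\D$ and a compact connected set $S\subset\D$, possibly a point, we define
\[
d(w,S)\doteq\nu\big(\{\text{leaves having $w$ on one side and $S$ on the other}\}\big).
\]
This is the distance in the $\R$-tree dual to the vertical foliation, compare \cite{Wo}.

\begin{lemma}\label{lem:d}
The function $d$ has the following properties.
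\begin{enumerate}
\item\label{d1} $|d(w,S)-d(w',S)|\le d(w,w')\le\int_\gamma|dx|$ for every rectifiable path $\gamma$ from $w$ to $w'$.
\item\label{d2} In a rectangle, $d(w,w')=|x(w)-x(w')|$ and $d(\cdot,S)=\dist(x,I)+\mathrm{const}$, where $I$ is an interval which reduces to a point if $S$ does. Hence $d(\cdot,S)$ is subharmonic in $\D$, and $|\nabla d(\cdot,w')|^2=|\Phi|$ a.e.
\item\label{d3} If $d(w_0,w_0')>0$, then $d(w,w')=d(w,w_0')+d(w_0,w')-d(w_0,w_0')$ for $(w,w')$ near $(w_0,w_0')$.
\end{enumerate}
\end{lemma}

\begin{proof}
A leaf which misses $w,w'$ and separates exactly one of them from $S$ separates $w$ from $w'$. It then meets $\gamma$. This gives \eqref{d1}.

The leaves crossing a rectangle are ordered by $x$. Those with $S$ on their right come first, those meeting $S$ come next, and those with $S$ on their left come last. No other leaf separates two points of the rectangle. This gives \eqref{d2}, the zeros of $\Phi$ being removable because $d(\cdot,S)$ is continuous.

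In \eqref{d3}, some leaf separates small discs $B\ni w_0$ and $B'\ni w_0'$, so every leaf misses $B$ or $B'$. For $w\in B$ and $w'\in B'$, each leaf therefore contributes equally to the two sides of the identity.
\end{proof}

\subsection{The equation in natural coordinates}\label{s:nat}
Let $h=f^{-1}$ be a smooth diffeomorphism such that $\Phi=H(Dh)\not\equiv0$ is holomorphic. Note that $K=1$ exactly at the zeros of $\Phi$. We introduce the following nondecreasing functions of $K$:
\[
\ell\doteq\log k=\tfrac12\log\frac{K-1}{K+1},\qquad m\doteq\log\Psi'(K),\qquad\Theta\doteq\ell+m.
\]
In natural coordinates $H(Dh)=1$. Hence $h_x=\lambda_1e^{i\theta}$ and $h_y=i\lambda_2e^{i\theta}$, where $\lambda_1/\lambda_2=\sigma$ and $\Psi'(K)(\lambda_1^2-\lambda_2^2)=4$. That is, $\lambda_{1,2}=e^{-m/2}(e^{-\ell/2}\pm e^{\ell/2})$. The field $\xi\doteq\nabla(x\circ f)=\lambda_1^{-1}e^{i\theta}$, defined up to sign, satisfies
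\begin{equation}\label{xi}
A_f\xi=\sigma_f\xi,\qquad2|\xi|^2=\Lambda'(\sigma_f).
\end{equation}
Differentiation gives $2\,d\lambda_1=-\lambda_2b_2\,d\Theta$ and $2\,d\lambda_2=-\lambda_1b_1\,d\Theta$, where
\[
b_1\doteq\frac{\ell'+\sigma^{-1}m'}{\ell'+m'}\in[\sigma^{-1},1],\qquad b_2\doteq\frac{\ell'+\sigma m'}{\ell'+m'}\in[1,\sigma].
\]
The identity $h_{xy}=h_{yx}$ reads $\lambda_2\theta_x=-(\lambda_1)_y$ and $\lambda_1\theta_y=(\lambda_2)_x$, that is,
\begin{equation}\label{CR}
2\theta_x=b_2\Theta_y=\ell_y+\sigma m_y,\qquad-2\theta_y=b_1\Theta_x=\ell_x+\sigma^{-1}m_x.
\end{equation}
We draw two consequences. First, $2h_{xx}/b_2=e^{i\theta}(i\lambda_1\Theta_y-\lambda_2\Theta_x)=-2h_{yy}/b_1$, so
\begin{equation}\label{nondiv}
h_{yy}+\kappa\,h_{xx}=0,\qquad\kappa\doteq b_1/b_2\in(0,1].
\end{equation}
Second, we eliminate $\theta$ from \eqref{CR} and write the weak form of the result in the variable $z=h(w)$. This gives
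\begin{equation}\label{eqK}
\dv(B\nabla K_f)=0\quad\text{in }\{K_f>1\},\qquad B\doteq\ell'(K_f)A_f+m'(K_f)\Id.
\end{equation}
Since $B$ is smooth and positive on this set, the maximum of $K_f$ over a closed disc is attained on its boundary.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The map of Theorem \ref{thm:rigid} is a local minimizer in $\D$, so that theorem gives \eqref{it3}$\Rightarrow$\eqref{it1}.

To see that \eqref{it2}$\Rightarrow$\eqref{it3}, let $f$ be a local minimizer and let $B\Subset\Omega$ be a disc. A similarity and the Riemann map of the Jordan domain $f(B)$ turn $f|_{\overline B}$ into an element of $\F$. Every competitor $g$ on $B$ belongs to $W^{1,1}(B)$, because $|Dg|^2=2K_g\det Dg$, and can thus be glued to $f$. So $f|_{\overline B}$ is the minimizer provided by \eqref{it2}.

It remains to show \eqref{it1}$\Rightarrow$\eqref{it2}. Assume \eqref{L}, and fix $f_0\in\F$ with $\E(f_0)<\infty$. If $\F(f_0)$ contains a M\"obius map, then this map is the only minimizer, since $\E(g)=\pi$ forces $g$ to be holomorphic. We exclude this case. Then no holomorphic function in $C(\overline\D)$ has boundary values $f_0^{-1}$.

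\medskip

\fbox{Step 1: approximation.} For each integer $N\ge2$ choose a smooth nondecreasing function $\vartheta_N(t)\le t$ which equals $t$ on $[1,N]$, is constant on $[N+1,\infty)$, and satisfies $\Psi'(\vartheta_N)\le2\Psi'(N)$. Then $\Psi_N(t)\doteq1+\int_1^t\Psi'(\vartheta_N)$ is convex and eventually affine, and
\begin{equation}\label{trunc}
\Psi_N\le\Psi,\qquad\Psi_N=\Psi\text{ on }[1,N],\qquad\Psi_N'\le\min\{\Psi',2\Psi'(N)\}.
\end{equation}
Let $\E_N,\Lambda_N,W_N,H_N$ be the associated objects. Corollary \ref{cor:ex} provides $f_N\in\F(f_0)$, a smooth diffeomorphism of $\D$ with inverse $h_N$, such that $\Phi_N\doteq H_N(Dh_N)$ is holomorphic and integrable, and
\begin{equation}\label{bound}
\frac12\int_\D|Dh_N|^2=\int_\D K_{f_N}\le\E_N(f_N)\le\E(f_0).
\end{equation}
As $h_N$ is not holomorphic, $\Phi_N\not\equiv0$. Let $d_N$ and $\xi_N$ be as in Sections \ref{s:qd} and \ref{s:nat}, and write $\sigma_N\doteq\sigma_{f_N}$. For $g\in\F(f_0)$, set
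\[
R_N\doteq\big[\Lambda_N(\sigma_g)-\Lambda_N(\sigma_N)-\Lambda_N'(\sigma_N)(\sigma_g-\sigma_N)\big]+2\big[\sigma_g|\xi_N|^2-A_g\xi_N\cdot\xi_N\big].
\]
Both brackets are nonnegative. By \eqref{xi}, $\xi_N$ is bounded and
\[
R_N=\Lambda_N(\sigma_g)-\Lambda_N(\sigma_N)-2(A_g-A_{f_N})\xi_N\cdot\xi_N.
\]
We apply Theorem \ref{thm:RS} to $\Phi_N$ and $p=f_N\circ g^{-1}$. By \eqref{cov}, the two integrals on its right-hand side are $\int A_g\xi_N\cdot\xi_N<\infty$ and $\int A_{f_N}\xi_N\cdot\xi_N$. Therefore $\delta(w)\doteq d_N(w,p(w))$ lies in $W^{1,2}_0(\D)$, and
\begin{equation}\label{key}
\E_N(f_N)+\int_\D R_N\,dz+2\int_\D|\nabla\delta|^2dw\le\E_N(g)\le\E(g).
\end{equation}
When $g=f_0$ we write $p_N$ and $\delta_N$ for $p$ and $\delta$. By \eqref{key}, the functions $\delta_N$ are bounded in $W^{1,2}_0(\D)$.

\medskip

\fbox{Step 2: compactness.} The $h_N$ are homeomorphisms with fixed boundary values and bounded Dirichlet energy. By the Courant--Lebesgue lemma, a subsequence converges to a map $h$, uniformly on $\overline\D$ and weakly in $W^{1,2}$. Proposition \ref{prop:K} shows that on each compact subset of $\D$ the distortion $K_{f_N}$ is bounded uniformly for large $N$. By Theorem \ref{thm:known}\eqref{k4} we may assume that $f_N\to f$ locally uniformly in $\D$. Then $h\circ f$ is the identity of $\D$. In particular $f(\D)\subset\D$.

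Next we bound $\Phi_N$. The function $v_N\doteq d_N(\cdot,p_N(0))$ is nonnegative and subharmonic, and
\[
v_N(w)\le\delta_N(w)+d_N(p_N(w),p_N(0)).
\]
By Lemma \ref{lem:d}\eqref{d1}, the last term is at most the integral of $|\xi_N|$ over the segment from $f_0^{-1}(0)$ to $f_0^{-1}(w)$. This is locally bounded by \eqref{xi} and Proposition \ref{prop:K}. So $v_N$ is bounded in $L^2_{\loc}$, and Caccioppoli's inequality bounds $|\Phi_N|=|\nabla v_N|^2$ in $L^1_{\loc}$. Along a further subsequence, $\Phi_N\to\Phi$ locally uniformly. Since $|(h_N)_{\bar w}|^2\le|\Phi_N|$ and $h$ is not holomorphic, $\Phi\not\equiv0$.

\medskip

\fbox{Step 3: the limit is a diffeomorphism.} Proposition \ref{prop:hair} gives $h(\D)\subset\D$. We may then pass to the limit in $f_N(h_N(w))=w$. Hence $h$ is a homeomorphism of $\overline\D$ with inverse $f$.

Let $U\Subset\D$ be a disc. The sets $h_N(U)$ stay in a compact subset of $\D$, so there is an integer $N_1$ such that $K_{h_N}\le N_1$ in $U$ for large $N$. On matrices with $K\le N_1$ we have $H_N=H_{N_1}=H$. By \eqref{W2}, $DW_N-DW_{N_1}$ is there a constant multiple of the derivative of the determinant. Thus
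\begin{equation}\label{N1}
\dv DW_{N_1}(Dh_N)=0,\qquad H_{N_1}(Dh_N)=\Phi_N\qquad\text{in }U.
\end{equation}
The estimate in Theorem \ref{thm:reg}, applied in the natural coordinates of $\Phi_N$, shows that $Dh_N\to Dh$ locally uniformly off the zeros of $\Phi$. By \eqref{bound} the convergence also holds in $L^1(U)$, so \eqref{N1} passes to the limit. By Theorem \ref{thm:reg} again, $h$ is a smooth diffeomorphism, and $H(Dh)=\Phi$.

\medskip

\fbox{Step 4: minimality and uniqueness.} Let $g\in\F(f_0)$. Off a discrete set we have $Df_N\to Df$ and, up to sign, $\xi_N\to\xi\ne0$. Fatou's lemma in \eqref{key} yields
\[
\E(f)+\int_\D\Big(\big[\Lambda(\sigma_g)-\Lambda(\sigma_f)-\Lambda'(\sigma_f)(\sigma_g-\sigma_f)\big]+2\big[\sigma_g|\xi|^2-A_g\xi\cdot\xi\big]\Big)dz\le\E(g).
\]
So $f$ belongs to $\F(f_0)$ and is a minimizer. If $g$ is another one, both brackets vanish a.e. Strict convexity gives $\sigma_g=\sigma_f$, and then $A_g\xi=\sigma_f\xi$. Hence $A_g=A_f$. The $W^{1,2}_{\loc}$ map $f\circ g^{-1}$ is therefore holomorphic. It is the identity on $\partial\D$, so $g=f$. \qed

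\section{An algebraic inequality}\label{sec:alg}

In this section $\Psi$ is eventually affine. The next lemma is the counterpart, for $H$, of the ellipticity of the Hopf differential on quasiconformal matrices \cite[Lemma 4.1]{HMT}. Since we use it in natural coordinates, it is enough to compare matrices on which $H$ agrees. Inequalities of this type originate with V. \v Sver\'ak \cite{Sv}. Closely related statements for \eqref{AH} appear in \cite[Section 3]{GT} and in \cite{MY2,MY3}.

\begin{lemma}\label{lem:ell}
Let $\det X\ge0$, $\det Y\ge0$ and $H(X)=H(Y)\ne0$. With $k_1\doteq|X_-|/|X_+|$ and $k_2\doteq|Y_-|/|Y_+|$,
\begin{equation}\label{ell1}
(1-k_1k_2)|X-Y|^2\le4\det(X-Y).
\end{equation}
Consequently there is $C=C(\Psi)$ such that
\begin{equation}\label{ell2}
|X-Y|^2\le\langle DW(X)-DW(Y),X-Y\rangle+C\det(X-Y).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $r\doteq|X_+|\ge s\doteq|Y_+|$. The hypothesis gives $\Psi'(t(X))k_1r^2=\Psi'(t(Y))k_2s^2$. The weight $\Psi'(t)$ is a nondecreasing function of $k$. Hence $k_1\le k_2$, and then $k_1r^2\ge k_2s^2$. With $\lambda\doteq\sqrt{k_1k_2}$, these two inequalities place both $k_1r$ and $k_2s$ in $[\lambda s,\lambda r]$. Since $H(X)$ and $H(Y)$ have the same argument, the angle between $X_-$ and $Y_-$ equals the angle $\beta$ between $X_+$ and $Y_+$. Therefore
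\[
|X_--Y_-|^2=(k_1r-k_2s)^2+2\lambda^2rs(1-\cos\beta)\le\lambda^2|X_+-Y_+|^2,
\]
and \eqref{ell1} follows from \eqref{alg}.

If $K(X),K(Y)\ge T$, the first term on the right of \eqref{ell2} is $\Psi'(T)|X-Y|^2$, and the second is nonnegative. Otherwise one of the matrices is quasiconformal, and $1-k_1k_2$ is bounded below in terms of $T$. Then \eqref{ell2} follows from \eqref{ell1} and the Lipschitz continuity of $DW$.
\end{proof}

\section{Auxiliary results}\label{sec:aux}

\subsection{Eventually affine integrands}
Smoothness off the zeros of $\Phi$ in the next theorem is essentially contained in \cite{GT}. We need in addition that nothing degenerates at the zeros.

\begin{Teo}\label{thm:reg}
Let $\Psi$ be eventually affine. Let $h\in W^{1,2}_{\loc}$ be a homeomorphism on a domain, such that $\dv DW(Dh)=0$ and $\Phi\doteq H(Dh)$ is holomorphic. Then $h$ is a smooth diffeomorphism. If $\Phi\equiv1$, then $Dh$ satisfies interior $C^\alpha$ estimates depending only on $\Psi$ and $\|Dh\|_{L^2}$.
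\end{Teo}

\begin{proof}
We have $\det Dh\ge0$ a.e. If $\Phi\equiv0$, this forces $h$ to be conformal, so let $\Phi\not\equiv0$. The hypotheses are conformally invariant, with $\Phi$ transforming as a quadratic differential. Away from the zeros we may thus assume $\Phi\equiv1$.

For small $e\in\C$ put $v\doteq h(\cdot+e)-h$. We use \eqref{ell2} with $X=Dh(\cdot+e)$ and $Y=Dh$, multiply by the square of a cutoff $\eta$, and integrate. Let $a\in\C$. Testing the equation with $\eta^2(v-a)$ and using $\int\det D(\eta(v-a))=0$, we obtain
\[
\int\eta^2|Dv|^2\le C\int|\nabla\eta|^2|v-a|^2.
\]
Hole filling and Morrey's lemma bound $v/|e|$ in $C^\alpha_{\loc}$ by $C\|Dh\|_{L^2}$. This is the stated estimate. Now $Dh\ne0$, and away from $0$ the function $W$ is smooth and satisfies the strong Legendre--Hadamard condition. Schauder theory \cite{GM} gives $h\in C^\infty$. If $\det Dh$ vanished at a point, then nearby we would have $K_h>T$, so $h$ would be harmonic. This is impossible, since by Lewy's theorem an injective planar harmonic map has nonzero Jacobian.

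Let now $w_*$ be a zero of $\Phi$. Small circles around $w_*$ are mapped to smooth Jordan curves, whose tangents turn once. As $|h_{\bar w}|<|h_w|$, the winding number of $h_w$ along these circles is zero. Hence
\[
\omega\doteq\Phi/h_w^2,\qquad|\omega|=k\,\Psi'(K_h)\le\Psi'(T),
\]
has positive winding number. In natural coordinates $\omega=e^{\Theta-2i\theta}$. Since $m'=0$ for $K\ge T$, we have $b_1,b_2\in[\frac1{2T},2T]$. So \eqref{CR} shows that $\omega$ is quasiregular in a punctured neighborhood of $w_*$. By Theorem \ref{thm:known}\eqref{k4} it extends H\"older continuously to $w_*$, and the winding number forces $\omega(w_*)=0$.

Now $k$ is a Lipschitz function of $|\omega|$, so it is H\"older continuous and vanishes at $w_*$. The gradient of $\overline\Phi/|\Phi|$ is $O(|w-w_*|^{-1})$. Therefore the Beltrami coefficient $k\overline\Phi/|\Phi|$ of $h$ is H\"older continuous near $w_*$. By Theorem \ref{thm:known}\eqref{k4}, $h$ is $C^{1,\alpha}$ there, with $\det Dh(w_*)>0$. Smoothness follows as before.
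\end{proof}

\begin{Cor}\label{cor:ex}
Let $\Psi$ be eventually affine and $f_0\in\F$. There is $f\in\F(f_0)$ with $\E(f)\le\E(f_0)$ such that $h=f^{-1}$ is a smooth diffeomorphism of $\D$, $\dv DW(Dh)=0$, and $H(Dh)$ is holomorphic and integrable.
\end{Cor}

\begin{proof}
The functional $\int_\D W(Dh)$ is coercive and weakly lower semicontinuous \cite{AF}, so it has a minimizer $h$ in $f_0^{-1}+W^{1,2}_0$. Outer variations give $\dv DW(Dh)=0$. By \eqref{DW}, domain variations show that $H(Dh)\in L^1$ is holomorphic. Also by \eqref{DW}, the components of $h$ solve one and the same uniformly elliptic equation. They are therefore continuous on $\overline\D$, and $h$ is a homeomorphism by Theorem \ref{thm:known}\eqref{k3}. Theorem \ref{thm:reg} now applies. The energy inequality follows from \eqref{W2} by a change of variables.
\end{proof}

\subsection{The distortion bound}

\begin{prop}\label{prop:K}
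Assume \eqref{L}, and let $f_N$ be as in Step 1 of Section \ref{sec:proof}. For each $R>0$ there is $K_0$ such that $K_{f_N}(z_0)\le K_0$ whenever $N>K_0$ and $\overline{B_{2R}(z_0)}\subset\D$.
\end{prop}

\begin{proof}
All discs are centered at $z_0$. We write $K=K_{f_N}$ and use \eqref{eqK} with $m=\log\Psi_N'$.

\smallskip
\emph{Case 1: $\Psi'$ is unbounded.} Let $i_0\ge2$ satisfy $t_{i_0-1}\ge2$, and suppose that $m(K(z_0))\ge2^{i_0}$. For $i\ge i_0$ let $r_i$ be the least $r\in[R/2,R]$ with $\max_{\overline{B_r}}m(K)\ge2^i$, or $r_i=R$ if there is none. The numbers $\rho_i\doteq r_{i+1}-r_i$ add up to $R/2$.

Fix $i$ with $\rho_i>0$, and put $t\doteq t_{i-1}$. Since $m$ reaches the value $2^i$, \eqref{trunc} gives $t\le N$. Thus $\Psi_N(t)=\Psi(t)$ and $m(t)=2^{i-1}$. On $S_i\doteq B_{r_{i+1}}\cap\{K>t\}$ we have $2^{i-1}\le m(K)\le2^{i+1}$, so no point belongs to more than three of these sets. Since $\Psi_N(s)/s$ is nondecreasing,
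\begin{equation}\label{ei}
|S_i|\le\int_{S_i}\frac Kt\le e_i\doteq\frac1{\Psi(t)}\int_{S_i}\Psi_N(K).
\end{equation}
Define $P(s)\doteq m(s)-m(t)+t(\ell(s)-\ell(t))$ for $s\ge t$, and $P(s)\doteq0$ for $s\le t$. As $-t\ell(t)\le2$ and $A_{f_N}\le2K\Id$, on $S_i$ we have
\[
0\le P(K)\le2^{i+2},\qquad m'(K)\le P'(K),\qquad m'(K)\Id\le B\le\frac{2K}tP'(K)\Id.
\]
Let $\eta$ be a cutoff supported in $B_{r_{i+1}}$, equal to $1$ on $B_{r_i+\rho_i/2}$, with $|\nabla\eta|\le4/\rho_i$. Testing \eqref{eqK} with $\eta^2P(K)$ gives
\begin{equation}\label{cacc}
\int_{S_i}\eta^2|\nabla(m(K))|^2\le\int_{S_i}\eta^2P'\,B\nabla K\cdot\nabla K\le4\int_{S_i}\frac{P^2}{P'}B\nabla\eta\cdot\nabla\eta\le C\frac{4^ie_i}{\rho_i^2}.
\end{equation}
By the maximum principle, each circle of radius $r\in(r_i,r_i+\rho_i/2)$ contains a point where $m(K)\ge2^i$. Either the circle lies in $S_i$, or $m(K)$ drops to $2^{i-1}$ along it. In both cases
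\[
1\le\frac{\mathcal H^1(\partial B_r\cap S_i)}{\pi R}+2^{1-i}\int_{\partial B_r\cap S_i}|\nabla(m(K))|.
\]
We integrate in $r$ and use \eqref{ei}, \eqref{cacc} and $\rho_i\le R$. The result is $\rho_i^2\le Ce_i$, with $C$ absolute. By the Cauchy--Schwarz inequality and \eqref{bound},
\[
\frac R2=\sum_{i\ge i_0}\rho_i\le C\,\E(f_0)^{1/2}\Big(\sum_{i\ge i_0}\frac1{\Psi(t_{i-1})}\Big)^{1/2}.
\]
By \eqref{Lsum} this is false for some $i_0$ independent of $N$ and $z_0$. For that index $m(K(z_0))<2^{i_0}$, and we can take $K_0=t_{i_0}$.

\smallskip
\emph{Case 2: $\Psi'$ is bounded.} Now let $P\doteq\sup m-m(K)-\ell(K)>0$. Equation \eqref{eqK} reads $\dv(\tilde B\nabla P)=0$, where $\tilde B\doteq B/(\ell'+m')$ has eigenvalues in $[\frac1{2K},2K]$. Let $\eta$ be a cutoff between $B_R$ and $B_{2R}$. We test with $\eta^2(P^{-1}-1)^+$, which vanishes near $\{K=1\}$. For $u\doteq\log^+(1/P)$ this gives
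\[
\int\eta^2\frac{|\nabla u|^2}K\le16\int K|\nabla\eta|^2.
\]
By \eqref{bound}, $\int_{B_R}|\nabla u|\le C$. On at least half of $B_R$ we have $K\le2\E(f_0)/|B_R|$, and there $u\le C$. Thus $u$ is bounded in $W^{1,1}(B_R)$, and so $u\le C$ on some circle around $z_0$. The maximum principle yields $u(z_0)\le C$. With $t\doteq\min\{K(z_0),N\}$ we conclude that
\[
e^{-C}\le P(z_0)\le\log\sup\Psi'-\log\Psi'(t)-\ell(t).
\]
The right-hand side tends to $0$ as $t\to\infty$, so $t\le K_0$.
\end{proof}

\subsection{Absence of hairs}

\begin{prop}\label{prop:hair}
The map $h$ of Step 2 of Section \ref{sec:proof} satisfies $h(\D)\subset\D$.
\end{prop}

\begin{proof}
Suppose that $Z\doteq h^{-1}(\zeta)$ meets $\D$ for some $\zeta\in\partial\D$. The set $Z$ is compact, and it meets $\partial\D$ only at $\zeta'\doteq f_0(\zeta)$. The functions $u_N\doteq1-\operatorname{Re}(\bar\zeta h_N)\ge0$ converge uniformly to a function $u$ with zero set $Z$. They have no critical points, and they solve \eqref{nondiv} in the natural coordinates of $\Phi_N$. We shall use the following observation.
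\begin{itemize}
\item[$(*)$] Let $G\Subset\D$ be open, and let $\phi_N\to\phi$ in $C(\overline G)$. Suppose that $\phi_N-Mu_N$ has no positive local maximum in $G$, for all $M>0$ and all large $N$. If $w\in Z\cap G$ and $\phi(w)>0$, then $\phi\ge\phi(w)$ at some point of $Z\cap\partial G$.
\end{itemize}
Indeed, letting $N\to\infty$ gives $\max_{\partial G}(\phi-Mu)\ge\phi(w)$, and we then let $M\to\infty$.

\smallskip
\emph{Claim 1: a vertical trajectory of $\Phi$ which meets $Z$ is contained in $Z$.} Center natural coordinates at $w\in Z\cap\D$, where $\Phi(w)\neq0$. Since $Z$ is closed and the sign of the coordinates is arbitrary, it is enough to show that $(0,L)\in Z$ for small $L>0$. If not, choose a small $\eta>0$ such that $[-\eta,\eta]\times\{L\}$ misses $Z$. On $G\doteq(-\eta,\eta)\times(-L,L)$ let
\[
\phi\doteq\big((\eta^2-x^2)^+\big)^2e^{4y/\eta},
\]
and define $\phi_N$ by the same formula in natural coordinates of $\Phi_N$ converging to $(x,y)$. Where $\phi>0$ we have, for every $\kappa\in(0,1]$,
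\[
\phi_{yy}+\kappa\phi_{xx}=e^{4y/\eta}\big[16\eta^{-2}(\eta^2-x^2)^2+\kappa(12x^2-4\eta^2)\big]>0.
\]
So $(*)$ applies. But $\phi<\phi(w)$ on $Z\cap\partial G$, a contradiction.

\smallskip
\emph{Claim 2: if a zero $w_*$ of $\Phi$ lies in $Z$, then so do at least two of its prongs.} Suppose not. If points of $Z$ off the prongs accumulated at $w_*$, their trajectories would accumulate on two prongs, which would lie in $Z$ by Claim 1. Hence, for a small disc $G$ around $w_*$ in the standard chart, $Z\cap\overline G$ is $\{w_*\}$ or a single radius. The first option is excluded by $(*)$ with $\phi_N\equiv1$.

In the second, let $w_1\in\partial G$ be the end of the radius. Let $d_N^*$ be the function $d$ associated with $-\Phi_N$, and put $\phi_N\doteq\exp d_N^*(\cdot,w_1)$. These functions are equi-Lipschitz on $\overline G$, so a subsequence converges to some $\phi$. At a zero of $\Phi_N$, the function $\phi_N$ is differentiable with vanishing gradient, by Lemma \ref{lem:d}\eqref{d1}, whereas $\nabla u_N\ne0$. At any other point, by Lemma \ref{lem:d}\eqref{d2}, $\phi_N$ is touched from below by a function $ce^{\pm y}$ with $c>0$, which is a strict subsolution of \eqref{nondiv}. So $(*)$ applies. For $w\ne w_1$ on the radius and close to $w_1$, however, $\phi(w)=e^{|y(w)-y(w_1)|}>\phi(w_1)$. This proves the claim.

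\smallskip
By the two claims, $Z$ contains a maximal vertical geodesic. Both its ends tend to $\zeta'$, so together with $\zeta'$ it forms a Jordan curve. As the $u_N$ have no interior maxima, $u=0$ inside this curve. Thus $Z$ has interior points, and it contains a closed horizontal arc $I$ of some $\Phi$-length $4\eps$. Let $I_N\to I$ be horizontal arcs of $\Phi_N$ of the same length. We denote by $\gamma(\tau)$ and $\gamma_N(\tau)$, $\tau\in[0,4\eps]$, the vertical trajectories through the points of $I$ and $I_N$ with arclength parameter $\tau$. In what follows $N$ is large.

For $\rho<1$ close to $1$, let $S_N\doteq p_N(\overline{B_\rho})$, where $B_\rho=B_\rho(0)$. The function $d_N(\cdot,S_N)$ is subharmonic, and it is at most $\delta_N$ on $\overline{B_\rho}$. Since $\delta_N$ is bounded in $W^{1,2}_0(\D)$, on $I_N$ we have
\[
d_N(\cdot,S_N)\le C\int_{\partial B_\rho}\delta_N\le C\int_{\D\setminus B_\rho}|\nabla\delta_N|\le C\sqrt{1-\rho}.
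\]
We fix $\rho$ so that the last quantity is at most $\eps$. A leaf which crosses $I_N$ and misses $S_N$ separates $S_N$ from an endpoint of $I_N$. Hence $\gamma_N(\tau)$ meets $S_N$ for a set of $\tau$ of measure at least $2\eps$.

Because $f_N\to f$ locally uniformly and $h\circ f$ is the identity, the sets $S_N$ lie in a fixed compact set $S\subset\D\setminus Z$. The Euclidean segments from $I_N$ to $S$ have $\Phi_N$-length bounded by some $L$. Let $\gamma_N^L(\tau)$ be the part of $\gamma_N(\tau)$ within $\Phi_N$-arclength $L$ of $I_N$. Trajectories minimize length, so $\gamma_N^L(\tau)$ meets $S$ whenever $\gamma_N(\tau)$ does.

The arcs $\gamma_N^L(\tau)$ are disjoint and cover a set $\Sigma_N$ of $\Phi_N$-area at most $8\eps L$. Let $r<r_0\doteq\frac12\dist(\zeta',I)$, and let $a_N$ be the measure of the set of $\tau$ for which $\gamma_N^L(\tau)$ meets $B_r(\zeta')$. Integrating $|w-\zeta'|^{-1}$ along these arcs, and then in $\tau$, we get
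\[
a_N\log\frac{r_0}r\le\int_{\Sigma_N\cap\{r<|w-\zeta'|<r_0\}}\frac{|\Phi_N|^{1/2}}{|w-\zeta'|}\le\Big(16\pi\eps L\log\frac{r_0}r\Big)^{1/2}.
\]
We fix $r$ so that $a_N\le\eps$. Then the set of $\tau$ for which $\gamma_N^L(\tau)$ meets $S$ and misses $B_r(\zeta')$ has measure at least $\eps$. We can therefore pick $\tau$ which has this property for infinitely many $N$, and for which $\gamma(\tau)$ is a leaf.

By Claim 1 this leaf lies in $Z$, so it tends to $\zeta'$ in both directions. It thus has a compact subarc through its point on $I$ which misses $S$ and has both ends in $B_r(\zeta')$. By continuous dependence the same holds for $\gamma_N(\tau)$ and $I_N$ when $N$ is large. This contradicts the choice of $\tau$.
\end{proof}

\section{Rigid boundary values}\label{sec:rigid}

Here we prove Theorem \ref{thm:rigid}. We assume that \eqref{L} fails, so that $\Psi'$ is unbounded and $\sum_i1/\Psi(t_i)=\infty$. Boundary values enter only through the next inequality.

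\begin{lemma}\label{lem:null}
If $f\in\F$, $g\in\F(f)$ and $\varphi,\psi\in\Lip(\overline\D)$, then
\[
\int_\D Q(\nabla\varphi,\nabla\psi)\,dz\ge0,\qquad\text{where }\ Q(a,b)\doteq A_ga\cdot a+A_fb\cdot b-2a^\perp\cdot b.
\]
\end{lemma}

\begin{proof}
Let $u\doteq\varphi\circ g^{-1}$, $u_0\doteq\varphi\circ f^{-1}$ and $v\doteq\psi\circ f^{-1}$. Since $u-u_0\in W^{1,2}_0(\D)$, we have $\int\nabla^\perp u\cdot\nabla v=\int\nabla^\perp u_0\cdot\nabla v=\int\nabla^\perp\varphi\cdot\nabla\psi$. By \eqref{cov}, the integral of $Q$ equals $\int|\nabla^\perp u-\nabla v|^2$.
\end{proof}

If $\nabla\psi$ could be replaced by an arbitrary vector field, the lemma would give $A_g\ge A_f$. We shall design $f$ so that this is allowed, by hiding the curl of the field in thin sets. The basic move pushes a line density one step to the right. For a function $q$ on $\R$, put $\|q\|\doteq\sup|q|+\Lip(q)$. If $q$ has compact support, let
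\[
u_q(z)\doteq\frac1{2\pi}\int_\R q(t)\log|z-t|\,dt,\qquad\text{so that }\ \Delta u_q=q\,\mathcal H^1|_\R.
\]

\begin{lemma}\label{lem:push}
There are absolute constants $R,C_0\ge2$ with the following property. Let $\rho$ vanish on $(-\infty,0]$, and let $\|\rho\|\le M$, where $M\ge2$. Then there is a Lipschitz function $q$, supported in $[0,2]$, such that $\rho-q$ vanishes on $(-\infty,1]$ and
\[
\|\rho-q\|\le M^{C_0},\qquad\Lip(u_q)\le M^{C_0},\qquad|\nabla u_q(z)|\le M^{-1}\ \text{ for }|z|\ge R.
\]
\end{lemma}

\begin{proof}
Let $n\doteq\lceil2\log_2M\rceil$ and $\omega(t)\doteq((t-1)(2-t))^+$. Let $\chi$ be $1$ on $(-\infty,1]$, $0$ on $[2,\infty)$ and affine in between. Polynomials $P$ of degree less than $n$ satisfy $\|P\|_{C^1([0,2])}\le C^n\|P\|_{L^2(\omega\,dt)}$, as one sees by expanding in the Legendre polynomials of $[\frac54,\frac74]$. There is exactly one such $P$ for which $q\doteq\chi\rho-\omega P$ is orthogonal to all of them. From $\int\omega P^2=\int\chi\rho P$ we get $\|q\|\le C_1^nM$, with an absolute constant $C_1\ge1$.

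Now $|\nabla u_q|=\frac1{2\pi}\big|\int q(t)(z-t)^{-1}dt\big|$, and the Cauchy integral of a Lipschitz function supported in $[0,2]$ is bounded by $C\|q\|$. As $n\le3\log_2M$, the first two estimates follow. For $|z|\ge R\doteq4C_1$, the vanishing moments give
\[
\Big|\int\frac{q(t)}{z-t}dt\Big|=\Big|\int\Big(\frac tz\Big)^n\frac{q(t)}{z-t}dt\Big|\le\Big(\frac2R\Big)^nC_1^nM=2^{-n}M\le M^{-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:thin}
Let $V\in C_c^\infty(B_2(0),\R^2)$ and $\eps\in(0,1)$. There are $\varphi,\psi\in\Lip(\overline\D)$, an open set $T\subset\D$ and a bounded measurable function $s:T\to[1,\infty)$ such that $\int_T\Lambda(s)\le\eps$ and
\begin{align}
&|\nabla\varphi|+|\nabla\psi-V|\le\eps&&\text{a.e.\ in }\D\setminus T,\label{off}\\
&|\nabla\varphi|^2\le\Lambda'(s),\qquad|s\nabla^\perp\varphi-\nabla\psi|^2\le s\Lambda(s)&&\text{a.e.\ in }T.\label{on}
\end{align}
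\end{lemma}

\begin{proof}
We first concentrate the curl of $V$ on horizontal lines. Write $z=z_1+iz_2$, and take equally spaced heights $-2=y_0<\dots<y_L=2$. For $y_l\le z_2<y_{l+1}$ define
\[
\tilde V(z)\doteq V(z)+\Big(\int_{y_l}^{z_2}\curl V(z_1,t)\,dt,\ 0\Big).
\]
We fix $L$ so large that $|\tilde V-V|\le\eps/2$. In $\D$ we have $\curl\tilde V=\sum_{l=1}^L\rho_l\,\mathcal H^1|_{\{z_2=y_l\}}$, where $\rho_l(z_1)\doteq\int_{y_{l-1}}^{y_l}\curl V(z_1,t)\,dt$ is smooth and supported in $[-2,2]$.

Next we choose the scales. Let $M_j\doteq\exp(C_0^j)\ge2^j$, and fix an integer $a$ with $2^a\ge4C_0$. Define $s_j\ge1$ by $s_j+s_j^{-1}=2t_{aj}$. For large $j$,
\begin{equation}\label{levels}
\Lambda'(s_j)\ge\tfrac14\exp(2^{aj})\ge4^jM_{j+1}^2.
\end{equation}
Since $\Psi(t_i)$ is increasing in $i$, we still have $\sum_j1/\Lambda(s_j)=\sum_j1/\Psi(t_{aj})=\infty$. Fix $j_0$ so large that \eqref{levels} holds for $j\ge j_0$ and
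\[
\max_l\|\rho_l\|\le M_{j_0},\qquad L\sum_{j\ge j_0}2^{-j}\le\frac\eps4,\qquad4\sup|\tilde V|^2\le s_{j_0}.
\]
Put $\eta\doteq\eps/(4\pi R^2L)$ and $r_j\doteq\eta/\Lambda(s_j)\le1$. Set $a_{j_0}\doteq-2$ and $a_{j+1}\doteq a_j+r_j$. Because the series diverges, there is a first index $j_1$ with $a_{j_1}\ge1$. From now on $j_0\le j<j_1$, so that $\sum_jr_j\le4$.

We now push each $\rho_l$ out of the disc. Start from $\rho_{l,j_0}\doteq\rho_l$. Suppose that $\rho_{l,j}$ vanishes on $(-\infty,a_j]$ and that $\sup|\rho_{l,j}|+r_j\Lip(\rho_{l,j})\le M_j$. Apply Lemma \ref{lem:push} to $\rho_{l,j}(a_j+r_j\,\cdot)$ and scale back to obtain $q_{l,j}$. As $r_{j+1}\le r_j$ and $M_j^{C_0}=M_{j+1}$, the function $\rho_{l,j+1}\doteq\rho_{l,j}-q_{l,j}$ satisfies the same hypotheses with index $j+1$. In the end, $\rho_l=\sum_jq_{l,j}$ on $(-\infty,1]$.

Let $u_{l,j}(z)\doteq u_{q_{l,j}}(z-iy_l)$ and $B_{l,j}\doteq B_{Rr_j}(a_j+iy_l)$. The gradient bounds of Lemma \ref{lem:push} are invariant under our rescaling. With \eqref{levels} they give
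\begin{equation}\label{ulj}
|\nabla u_{l,j}|\le2^{-j}\Lambda'(s_j)^{1/2}\ \text{ a.e.},\qquad|\nabla u_{l,j}|\le2^{-j}\ \text{ outside }B_{l,j}.
\end{equation}
The bounded field $\tilde V-\sum\nabla^\perp u_{l,j}$ is curl-free in $\D$, so it is the gradient of a Lipschitz function $\psi$. We set
\[
\varphi\doteq-\sum_{l,j}\frac{u_{l,j}}{s_j},\qquad T\doteq\D\cap\bigcup_{l,j}B_{l,j},\qquad s(z)\doteq\max\{s_j:z\in B_{l,j}\text{ for some }l\}.
\]
Then $\int_T\Lambda(s)\le\pi R^2L\sum_j\Lambda(s_j)r_j^2\le4\pi R^2L\eta=\eps$. Both \eqref{off} and the first inequality in \eqref{on} follow by summing \eqref{ulj}, since $\Lambda'(s)\ge1$ on $T$. For the second inequality we write
\[
s\nabla^\perp\varphi-\nabla\psi=-\tilde V-\sum_{l,j}\Big(\frac s{s_j}-1\Big)\nabla^\perp u_{l,j}.
\]
In $B_{l,j}$ we have $s\ge s_j$. By convexity, the square of the corresponding summand is at most
\[
4^{-j}s(s-s_j)\Lambda'(s_j)\le4^{-j}s\Lambda(s).
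\]
In $T\setminus B_{l,j}$ it is at most $4^{-j}s^2\le2\cdot4^{-j}s\Lambda(s)$. By the choice of $j_0$, the sum and $\tilde V$ each have norm at most $\frac12(s\Lambda(s))^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
Choose $V_n\in C_c^\infty(B_2(0),\R^2)$ such that every continuous field on $\overline\D$ is the uniform limit of a subsequence. We apply Lemma \ref{lem:thin} to $V_n$ and to a number $\eps_n\le\eps_{n-1}/2$, chosen inductively, and obtain $\varphi_n,\psi_n,T_n$ and a function $s^{(n)}$. Let $L_n\ge1$ bound $s^{(1)},\dots,s^{(n)}$, $|\nabla\varphi_n|^2$ and $|\nabla\psi_n|^2$. Since $\Lambda$ is superlinear, there is $c_n>0$ such that
\begin{equation}\label{super}
nL_n\sigma\le c_n+\Lambda(\sigma)\quad\text{for all }\sigma\ge1.
\end{equation}
We then require $c_n\eps_{n+1}\le1$ and $\log(1/\eps_{n+1})\ge nL_n$. The set $S_n\doteq\bigcup_{j>n}T_j$ has measure at most $2\eps_{n+1}$.

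On $T_n\setminus S_n$, let $A$ be a measurable field of symmetric matrices with eigenvalues $(s^{(n)})^{\pm1}$ and $A\nabla\psi_n=\nabla\psi_n/s^{(n)}$. On the rest of $\C$ let $A\doteq\Id$. The largest eigenvalue $\sigma$ of $A$ satisfies
\[
\int_\D\Lambda(\sigma)\le\pi+\sum_n\eps_n,\qquad\sigma\le L_n\ \text{ outside }S_n,\qquad\int_{S_n}\sigma\le4\eps_{n+1}.
\]
For $z\in\C$ and $r^2\ge\eps_{n+1}$ we thus have $\int_{B_{2r}(z)}\sigma\le CL_nr^2$. By the Cauchy--Schwarz inequality,
\[
\int_r^{2r}\Big(\int_{\partial B_t(z)}\sigma\Big)^{-1}dt\ge\frac1{CL_n}.
\]
Summing over dyadic $r\in[\eps_{n+1}^{1/2},\frac12]$, we see that the integral in Theorem \ref{thm:known}\eqref{k2} is at least $n/C$ for all large $n$, hence infinite. That theorem, followed by a Riemann map, gives $f\in\F$ with $A_f=A$ a.e.\ in $\D$. In particular $\E(f)<\infty$.

\medskip

Let $g\in\F(f)$ have finite energy. Fix $\phi\in C^1(\overline\D)$ and a continuous field $V$ on $\overline\D$, and pass to a subsequence with $V_n\to V$. We apply Lemma \ref{lem:null} to $\phi+\varphi_n$ and $\psi_n$. Write $a\doteq\nabla\phi+\nabla\varphi_n$, $b\doteq\nabla\psi_n$ and $s\doteq s^{(n)}$. On $T_n\setminus S_n$, the definition of $A$ and \eqref{on} give
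\[
Q(a,b)\le(\sigma_g-s)|a|^2+\frac{|sa^\perp-b|^2}s\le(\sigma_g-s)^+\big(2\Lambda'(s)+C\big)+C\Lambda(s)\le C\big(\Lambda(\sigma_g)+\Lambda(\sigma)\big).
\]
Here $C$ depends only on $\phi$. The right-hand side is a fixed integrable function, and $|T_n|\to0$. On $S_n$ we use \eqref{super}:
\[
\int_{S_n}Q(a,b)\le CL_n\int_{S_n}(\sigma_g+\sigma)\le\frac Cn\big(4+\E(g)+\E(f)\big)\to0.
\]
On the rest of $\D$, \eqref{off} shows that $(a,b)-(\nabla\phi,V)\to0$ uniformly. As $A_g$ and $A$ are integrable, we conclude that
\[
\int_\D Q(\nabla\phi,V)\ge0.
\]
By dominated convergence this holds for all bounded measurable $V$. We take $V=A^{-1}\nabla^\perp\phi$ on $\{\sigma\le\lambda\}$ and $V=0$ elsewhere, and let $\lambda\to\infty$. Since $\det A=1$, we have $A^{-1}e^\perp\cdot e^\perp=Ae\cdot e$ for every vector $e$. Therefore
\[
\int_\D(A_g-A)\nabla\phi\cdot\nabla\phi\ge0\qquad\text{for all }\phi\in C^1(\overline\D).
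\]
Let $\eta\in C_c^\infty(\D)$ and $e\in\R^2$. We add these inequalities for $\phi=\lambda^{-1}\eta\cos(\lambda e\cdot z)$ and $\phi=\lambda^{-1}\eta\sin(\lambda e\cdot z)$, and let $\lambda\to\infty$. This yields $\int\eta^2(A_g-A)e\cdot e\ge0$. So $A_g\ge A$ a.e. Both matrices have determinant one, hence $A_g=A_f$ a.e.

\medskip

Finally, suppose that $f$ is quasiconformal on a disc $B\subset\D$. Let $\chi$ be a diffeomorphism, other than the identity, which fixes all points outside a compact subset of $B$. Then $g\doteq f\circ\chi$ has finite energy, so $A_g=A_f$. Hence $g\circ f^{-1}$ is conformal on $f(B)$. It is the identity near the boundary, and therefore everywhere, which is absurd. If $f$ were $C^1$ on an open set, it would be quasiconformal near any point of that set where $\det Df>0$. Such points exist by Theorem \ref{thm:known}\eqref{k1}. \qed

\appendix

\section{Reich and Strebel's inequality revisited}\label{app}

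Without its left-hand side, the estimate below is a form of the main inequality of E. Reich and K. Strebel \cite{RS}. Its interpretation as a Dirichlet principle for maps into trees is known, see \cite{Wo,MS,SS}. The left-hand side is the convexity term of N. Korevaar and R. Schoen \cite[Section 2.2]{KS}. We give a direct proof, since our maps need not be locally quasiconformal.

\begin{Teo}\label{thm:RS}
Let $\Phi\not\equiv0$ be holomorphic and integrable in $\D$. Let $p\in W^{1,2}_{\loc}(\D,\R^2)$ be a homeomorphism of $\overline\D$ which fixes $\partial\D$ pointwise. Assume that $G\doteq|\nabla(x\circ p)|\in L^2(\D)$, where $x$ is the horizontal natural coordinate. Then $\delta(w)\doteq d(w,p(w))$ belongs to $W^{1,2}_0(\D)$, and
\[
\int_\D|\nabla\delta|^2\le\int_\D G^2-\int_\D|\Phi|.
\]
\end{Teo}

\begin{proof}
Since $d$ is locally Lipschitz, $\delta$ is continuous and lies in $W^{1,2}_{\loc}$. By Lemma \ref{lem:d}\eqref{d2}, for each $w'$ we have $|\nabla d(\cdot,w')|^2=|\Phi|$ and $|\nabla[d(p(\cdot),w')]|=G$ a.e. These two functions, $d(\cdot,w')$ and $d(p(\cdot),w')$, agree on $\{\delta=0\}$. Hence a.e.\ on that set $G^2=|\Phi|$ and $\nabla\delta=0$.

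Near a point $w_0$ of $U\doteq\{\delta>0\}$, Lemma \ref{lem:d}\eqref{d3} gives
\[
\delta(w)=d(w,p(w_0))+d(p(w),w_0)-\delta(w_0).
\]
By the same lemma, the local fields $\nabla d(\cdot,p(w_0))$ patch together to a field $e$ on $U$. It satisfies $|e|^2=|\Phi|$, $\dv e\ge0$ and $|\nabla\delta-e|=G$. Thus $\delta\in W^{1,2}(\D)$, and
\begin{equation}\label{expand}
\int_\D\big(G^2-|\Phi|\big)=\int_\D|\nabla\delta|^2-2\int_Ue\cdot\nabla\delta.
\end{equation}

We check that $\delta$ has zero trace. For a.e.\ $\zeta\in\partial\D$, the map $p$ is locally absolutely continuous on the radius ending at $\zeta$, we have $\int_{1/2}^1G(t\zeta)\,dt<\infty$, and $\delta(t\zeta)$ tends to the trace as $t\to1$. Since $\Phi\in L^1$, there are $r_j\to0$ such that the $\Phi$-length $l_j$ of $\D\cap\partial B_{r_j}(\zeta)$ tends to zero. This arc contains $(1-r_j)\zeta$, and also a point $p(\tau_j\zeta)$ with $\tau_j\to1$. By Lemma \ref{lem:d}\eqref{d1},
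\[
\delta((1-r_j)\zeta)\le l_j+\Big|\int_{\tau_j}^{1-r_j}G(t\zeta)\,dt\Big|\to0.
\]
So there are nonnegative $\phi_j\in C_c^\infty(\D)$ converging to $\delta$ in $W^{1,2}$. The functions $\min\{(\delta-1/j)^+,\phi_j\}$ are nonnegative, have compact support in $U$, and also converge to $\delta$ in $W^{1,2}$. Testing $\dv e\ge0$ with them gives $\int_Ue\cdot\nabla\delta\le0$, and \eqref{expand} completes the proof.
\end{proof}

\end{document}
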